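\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amscd,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Prism}{{\boldsymbol{\Delta}}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bW}{{\mathbb W}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\DMF}{{\mathscr{DMF}}}
\newcommand{\dR}{{\mathrm{dR}}}
\newcommand{\cris}{{\mathrm{cris}}}
\newcommand{\Maz}{{\mathrm{Maz}}}
\newcommand{\nil}{{\mathrm{nil}}}
\newcommand{\ind}{{\mathrm{ind}}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
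\newcommand{\iso}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Rees}{Rees}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\Eq}{Eq}
\DeclareMathOperator{\rk}{rk}

\newtheorem{Th}{Theorem}
\newtheorem{pr}{Proposition}[section]
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[pr]{Definition}
\newtheorem{rem}[pr]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Fontaine--Laffaille modules in all weights]{Prismatic $F$-gauges and Fontaine--Laffaille modules\\ in all Hodge--Tate weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

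\begin{abstract}
Terentiuk, Vologodsky and Xu identified the prismatic $F$-gauges over $W(k)$ of Hodge--Tate weights in $[0,p-2]$ with derived Fontaine--Laffaille modules. We extend this equivalence to all weights. For every $n$, the $F$-gauges of weights in $[0,n]$ over a $p$-torsion-free quasi-syntomic base are equivalent to Fontaine--Laffaille modules with a level structure modulo an explicit power of $p$. Over $W(k)$, a level structure modulo $p$ is a Sen operator. This gives a description by linear algebra in weights $[0,2p-3]$, both of $F$-gauges and, for odd $p$, of lattices in crystalline representations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Fontaine--Laffaille modules}
Let $k$ be a perfect field of characteristic $p$, put $W=W(k)$, and let $\sigma$ be the Frobenius of $W$. A quasi-coherent complex $\cM$ on the $p$-adic formal stack $\bA^1/\bG_m$ over $W$ is a sequence of $p$-complete complexes $F^i$ with maps $t\colon F^i\to F^{i-1}$. It has \emph{weights in $[0,n]$} if $F^i=0$ for $i>n$ and $t\colon F^i\to F^{i-1}$ is invertible for $i\le 0$. We then write $M=F^0$. As in \cite{TVX}, let $\DMF^{\mathrm{big}}_{[0,n]}(W)$ be the stable $\infty$-category of such $\cM$ together with an isomorphism
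\[
\varphi\colon \sigma^*(\cM_{t=p})\iso M .
\]
If $\cM$ is a vector bundle, then $\cM_{t=p}$ is the lattice $\widetilde M=\sum_i p^{-i}F^i\subset M[1/p]$, and one recovers the strongly divisible lattices of \cite{FL}.

\subsection{Prismatic $F$-gauges}
An $F$-gauge on a $p$-adic formal scheme $X$ is a quasi-coherent complex on the stack $X^{syn}$ of Drinfeld and Bhatt--Lurie \cite{Dri,Bha}. Terentiuk, Vologodsky and Xu constructed a functor
\[
\Phi_{\Maz}\colon \cD_{qc,[0,p-1]}(W^{syn})\to \DMF^{\mathrm{big}}_{[0,p-1]}(W)
\]
and proved that it is an equivalence in weights $[0,p-2]$ \cite[Theorem 3]{TVX}. In weights $[0,p-1]$ it is not faithful. In larger weights it is not defined, because the Frobenius on $\Fil^iA_{\cris}$ is divisible only by $p^{[i]}$, where $[i]=\min_{j\ge i}\ord(p^j/j!)$. This leaves two problems.
\begin{enumerate}
\item Find the structure which must be added to a filtered de Rham complex in order to recover an $F$-gauge of arbitrary weights.
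\item Determine exactly what $\Phi_{\Maz}$ forgets in weights $[0,p-1]$.
\end{enumerate}

\subsection{Main results}\label{ss:main}
Let $X$ be a $p$-torsion-free quasi-syntomic $p$-adic formal scheme, for instance $\Spf W$. Let $X^{\dR,+}\to X^{\cN}$ be the map from its Hodge filtered de Rham stack to its Nygaard filtered prismatization. For $m\geq 0$ let $Z_m\subset X^{\cN}$ be the scheme-theoretic image of $X^{\dR,+}\otimes\bZ/p^m$. A \emph{level $m$ structure} on $\cM\in\cD_{qc}(X^{\dR,+})$ is a complex on $Z_m$ together with an identification of its pullback with $\cM/p^m$. Set
\begin{equation}\label{eq:numbers}
l_m=\min\{l:\ord (pl)!>m\},\qquad n_m=[p\,l_m]+m+1-l_m .
\end{equation}
We show that a level $m$ structure makes it possible to define the Frobenius twist of $\cM$ in weights $[0,n]$, for all $n\le n_m$. This leads to a category $\DMF^{(m)}_{[0,n]}(X)$ of \emph{Fontaine--Laffaille modules of level $m$} (Definition \ref{df:DMF}). For $X=\Spf W$ and $m=0$ it is $\DMF^{\mathrm{big}}_{[0,n]}(W)$.

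\begin{Th}\label{th:all}
Let $X$ be non-empty, $m\ge0$, and $0\le n\le n_m$. There is a functor
\[
\Phi_m\colon \cD_{qc,[0,n]}(X^{syn})\to \DMF^{(m)}_{[0,n]}(X),
\]
which is $\Phi_{\Maz}$ when $X=\Spf W$ and $m=0$. It is an equivalence if and only if $n<(p-1)l_m$.
\end{Th}

We have $n_m\le (p-1)l_m$ and $n_m\to\infty$ (Lemma \ref{lm:numbers}). So every interval $[0,n]$ is covered, for every prime $p$. For $m\le p-1$ the range of the equivalence is
\[
n\le (m+1)(p-1)-1 .
\]

Over $W$, level one can be written out completely. Let $\sS_n$ be the category of pairs $(\cM,\Theta)$, where $\cM\in\cD_{qc}(\bA^1/\bG_m)$ has weights in $[0,n]$ and $\Theta\colon F^\bullet/p\to F^{\bullet-p}/p$ is a map of filtered complexes over $k$. Call such a pair a \emph{lattice} if $\cM$ is a vector bundle. Let $\sS_n^{\ind}\subset \sS_n$ be the subcategory generated by the lattices under colimits and shifts. It contains all pairs with $\cM$ perfect.

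Assume $n\le 2p-3$. Given a lattice, lift $\Theta$ to an endomorphism $\widetilde\Theta$ of $M$ with $\widetilde\Theta F^i\subset F^{i-p}$. For $e\in F^i$ put
\begin{equation}\label{eq:twist}
g_i(e)=p^{-i}\big(e+p^{p-1}\widetilde\Theta e\big),\qquad M_\Theta=\sum_i g_i(F^i)\subset M[1/p],
\end{equation}
and define an operator on $M_\Theta/p$ by
\begin{equation}\label{eq:twistSen}
\Theta' g_i(e)=-i\,g_i(e)+g_{i-p}(\widetilde\Theta e).
\end{equation}
The pair $\Tw(\cM,\Theta)=(M_\Theta,\Theta')$ is independent of the lift, and $\Tw$ extends uniquely to a colimit-preserving functor $\sS_n^{\ind}\to\sS_0$.

\begin{Th}\label{th:Sen}
Let $p$ be odd and $n\le 2p-3$. Then $\cD_{qc,[0,n]}(W^{syn})$ is equivalent to the category of objects $(\cM,\Theta)\in\sS_n^{\ind}$ equipped with an isomorphism
\[
\varphi\colon\sigma^*\Tw(\cM,\Theta)\iso (M,\Theta).
\]
An $F$-gauge is perfect (resp.~a vector bundle) if and only if the corresponding $\cM$ is.
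\end{Th}

By Theorem \ref{th:all}, the bound $2p-3$ is optimal at level one. In Corollary \ref{cor:lattices} we deduce a classification, by filtered $W$-modules, of all lattices in crystalline representations with weights in $[0,2p-3]$.

The answer to the second problem holds for all $p$. For $p=2$ it covers the range $[0,2p-3]$. Let $(\cM,\varphi)\in\DMF^{\mathrm{big}}_{[0,p-1]}(W)$, put $G^i=(F^i/F^{i+1})/p$, and consider the maps
\[
\bar\varphi\colon\sigma^*\bigoplus_iG^i\iso M/p,\qquad \iota\colon G^{p-1}=F^{p-1}/p\to M/p,\qquad \pi\colon M/p\to G^0 .
\]
Let $\deg$ be the operator which acts on $G^i$ by $i$.

\begin{Th}\label{th:AS}
The category $\cD_{qc,[0,p-1]}(W^{syn})$ is equivalent to the category of objects $(\cM,\varphi)\in\DMF^{\mathrm{big}}_{[0,p-1]}(W)$ equipped with a map $\theta\colon G^{p-1}\to G^0$ in $\cD(k)$ and a homotopy
\begin{equation}\label{eq:AS}
\theta\simeq\pi\circ\bar\varphi\circ\sigma^*(\theta-\deg)\circ\bar\varphi^{-1}\circ\iota .
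\end{equation}
Under this equivalence, $\Phi_{\Maz}$ forgets $\theta$ and the homotopy.
\end{Th}

Thus the lifts of a Fontaine--Laffaille module to an $F$-gauge are the solutions of an Artin--Schreier equation; see Remark \ref{rem:AS}.

We compare these results with earlier work.

Firstly, at level zero, Theorem \ref{th:all} for $X=\Spf W$ is the main theorem of \cite{TVX}. For smooth $X$ over $W$, Imai, Kato and Youcis \cite{IKY} identified vector bundle $F$-gauges with Fontaine--Laffaille modules; see also W\"urthen \cite{Wur}. These equivalences are limited to weights $[0,p-2]$. What is new here is the theory in positive level.

Secondly, in weight $p-1$ the classical functor to Galois representations is fully faithful only on certain subcategories \cite{FL}, and Abrashkin \cite{Abr} modified the functor in order to treat this weight. The map $\pi\Theta\iota$ appears in \cite[Remark 5.23]{TVX}, in a formula for the difference between the Mazur and Deligne--Illusie decompositions. That formula suggested \eqref{eq:AS}, although our proof does not use it.

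Lastly, crystalline lattices of arbitrary weights can be studied through modules over power series rings \cite{Ber,Kis}, and they are classified by prismatic $F$-crystals \cite{BS}. The Sen operator on $F^\bullet/p$ is due to Drinfeld and Bhatt--Lurie \cite[\S6.5]{Bha}. Related symmetries are used in \cite{Pha,BGK} to constrain the Hodge filtration and the reduction of a crystalline lattice. Theorem \ref{th:Sen} says that, up to weight $2p-3$, this operator is all that has to be added to the filtration and the Frobenius.

\subsection{Overview of the proof}
On a semiperfectoid chart $R$, filtered crystals with a level $m$ structure are filtered modules over the ring
\[
A_m=\Prism_R+p^mA_{\cris}(R)\subset A_{\cris}(R).
\]
We divide the Frobenius by powers of a generator $d$ of the prismatic ideal, rather than by powers of $p$. The element $d/p$ is a unit of $A_{\cris}$, but it does not lie in $A_m$ for $m>0$. The main point is that $\varphi/d^i$ is defined on $\Fil^iA_m$ for all $i\le n_m$. If moreover $i<(p-1)l_m$, the divided Frobenii contract $A_m$ along a tower of rings converging to $\Prism_R$, and no step of the tower changes the category of modules with Frobenius. The contraction principle is familiar from the theory of frames \cite{Lau,GM}. The categorical form which we use is that of \cite[Lemma 5.19]{TVX}.

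Theorems \ref{th:Sen} and \ref{th:AS} follow from a computation at level one. The ring $A_1$ is the kernel of the Sen derivation $A_{\cris}\to A_{\cris}/p$. The $A_1$-module attached to a lattice has a basis given by a binomial series $(1+y)^{\widetilde\Theta}$, and applying the Frobenius to this series produces \eqref{eq:twist} and \eqref{eq:twistSen}.

\subsection{Further directions}
For $m\geq2$ we describe level structures as sheaves on an explicit nilpotent thickening of $Z_1$; we do not present them by operators and relations. We also do not give an analogue of the formulas \eqref{eq:twist}, \eqref{eq:twistSen} over a smooth base of positive dimension.

\subsection{Notations}
Categories of complexes are stable $\infty$-categories. Quotients such as $M/p$, fibre products and tensor products of complexes are derived. Graded modules are completed degree by degree, and $\hot$ is the completed tensor product. A subcategory \emph{generated} by some objects is the smallest full subcategory which contains them and is closed under colimits and shifts. The coordinates called $v_+,v_-$ in \cite{TVX} are denoted $u,t$; they have degrees $1,-1$. We write $\gamma_j(x)=x^j/j!$ and $(x)_j=x(x-1)\cdots(x-j+1)$.

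\section{Preliminaries}

\subsection{Filtered modules of bounded weights}
By a \emph{filtered ring} we mean a commutative ring $B$ with an invertible ideal $I$ and a multiplicative decreasing filtration by ideals, such that $\Fil^iB=B$ for $i\le0$ and every $\Fil^iB$ is derived $(p,I)$-complete. A morphism $B\to B'$ respects the filtrations and satisfies $IB'=I'$. Put $\Rees(B)=\bigoplus_i\Fil^iB$, with $t$ acting by the inclusions. Let $B\langle i\rangle$ be the free graded module on a generator of degree $i$.

Let $\cG_n(B)$ be the subcategory of complete graded complexes over $\Rees(B)$ generated by $B\langle 0\rangle,\dots,B\langle n\rangle$. By Morita theory it is the category of complete complexes over the ordinary ring
\[
\Lambda(B)=\mathrm{End}\big(B\langle 0\rangle\oplus\dots\oplus B\langle n\rangle\big)=(\Fil^{i-j}B)_{0\le i,j\le n}.
\]
In particular $\cG_0(B)=\widehat\cD(B)$. The inclusion $\cG_0(B)\subset\cG_n(B)$ has the right adjoint $\tau N=N^0$.

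\begin{lm}\label{lm:weights}
A complete graded complex $N$ lies in $\cG_n(B)$ if and only if $N/t$ vanishes in degrees $<0$ and $\overline N=N\hot_{\Rees(B)}(\gr^0B)[t]$ vanishes in degrees $>n$.
\end{lm}
\begin{proof}
The conditions hold for the generators and are stable under colimits. Conversely, let $N$ satisfy them. Replacing $N$ by the cone of its coreflection into $\cG_n(B)$, we may assume $N^i=0$ for $0\le i\le n$, and we must show $N=0$.

The first condition gives $N^i=0$ for all $i\le n$. Hence $N/t$ and $\overline N/t$ vanish in degrees $<n$. Therefore, for $i\le n$, the complex $\overline N^i$ is the completed colimit of $\overline N$ along $t$, which is zero. By the second condition $\overline N=0$. If $N/t$ were non-zero, its component of lowest degree would survive in $\overline N/t$. So $N/t=0$, and $N=0$.
\end{proof}

The next lemma is a categorical counterpart of the comparison between the Nygaard and Hodge filtrations; cf.~\cite{Hau}.

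\begin{lm}\label{lm:cartesian}
Let $f\colon B'\to B$ be an isomorphism on $\gr^i$ for $i<n$. Then
\[
(f^*,\tau)\colon\cG_n(B')\to\cG_n(B)\times_{\cG_0(B)}\cG_0(B')
\]
is an equivalence.
\end{lm}
\begin{proof}
The functor preserves colimits. For full faithfulness it suffices to consider maps out of $B'\langle i\rangle$. So we must show that
\[
N^i\to (f^*N)^i\times_{(f^*N)^0}N^0
\]
is an isomorphism for $0\le i\le n$. Both sides preserve colimits in $N$. For $N=B'\langle j\rangle$ the assertion is that $B'/\Fil^{i-j}\to B/\Fil^{i-j}$ is an isomorphism, which holds since $i-j\le n$.

It remains to see that an object $(N,E)$ of the target which receives no maps from the shifts of the $B'\langle i\rangle$ is zero. For such an object $N^i\times_{N^0}E=0$ for $0\le i\le n$. Taking $i=0$ gives $E=0$. Then $N^0=f^*E=0$, and so $N^i=0$ for all these $i$.
\end{proof}

\subsection{Frames}
Let $\psi\colon B\to B'$ be a continuous homomorphism between the underlying rings of two filtered rings, with $\psi(\Fil^iB)\subset I'^{\,i}$ for $0\le i\le n$. There is a unique colimit-preserving functor
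\[
T_\psi\colon\cG_n(B)\to\cG_0(B'),\qquad B\langle i\rangle\mapsto I'^{\,-i},
\]
which sends $x\in\Fil^{i-j}B=\Hom(B\langle i\rangle,B\langle j\rangle)$ to multiplication by $\psi(x)$. It is derived from a functor between ordinary additive categories. Its compatibility with morphisms of filtered rings on either side therefore requires no higher coherence data.

An \emph{$n$-frame} is a filtered ring $B$ with a continuous endomorphism $\varphi$ such that $\varphi(\Fil^iB)\subset I^i$ for $0\le i\le n$. We put $T=T_\varphi$ and
\[
\MF_n(B)=\Eq\big(T,\tau\colon\cG_n(B)\rightrightarrows\cG_0(B)\big).
\]

\begin{lm}\label{lm:contraction}
Let $f\colon B'\to B$ be a morphism of $n$-frames which is an isomorphism on $\gr^i$ for $i<n$. Assume that there is $\psi\colon B\to B'$ as above with $\psi f=\varphi_{B'}$ and $f\psi=\varphi_B$. Then $\MF_n(B')\to\MF_n(B)$ is an equivalence.
\end{lm}
\begin{proof}
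The functors $T$ for $B'$ and $B$ are $T_\psi f^*$ and $f^*T_\psi$. By Lemma \ref{lm:cartesian}, $\MF_n(B')$ is the category of quadruples
\[
\big(N\in\cG_n(B),\ E\in\cG_0(B'),\ \alpha\colon f^*E\simeq\tau N,\ \beta\colon T_\psi N\simeq E\big).
\]
The pair $(E,\beta)$ is a contractible choice. So the functor sending a quadruple to $(N,\alpha\circ f^*\beta)$ is an equivalence.
\end{proof}

\subsection{Semiperfectoid charts}\label{ss:charts}
Let $R_0$ be the $p$-completion of $\bZ_p[p^{1/p^\infty}]$. In $A_{\inf}(R_0)$ put
\[
\xi=p-[p^\flat],\qquad d=\varphi(\xi)=p-(p-\xi)^p .
\]
A \emph{chart} of $X$ is a quasi-syntomic map $\Spf R\to X$, where $R$ is quasiregular semiperfectoid and admits a map from $R_0$. The charts form a basis of the quasi-syntomic topology. Since $R_0$ is a perfectoid valuation ring and $R$ is $p$-torsion-free, any map $R_0\to R$ is quasi-syntomic \cite[\S4]{BMS}. We use the following standard facts \cite[\S\S5.3, 5.5, 6.1]{Bha}; see also \cite{GL,GM}.

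\begin{enumerate}
\item The stacks $R^{\cN}$ form a flat cover of $X^{\cN}$, and $\cD_{qc}(X^{\cN})=\lim_R\cD_{qc}(R^{\cN})$. The same descent holds for $X^{\Prism}$ and for the base changes of $X^{\cN}$.

\item The stack $R^{\cN}$ is $\Spf\Rees(\Prism_R)/\bG_m$, where the prism $(\Prism_R,I)$ has its Nygaard filtration. The stack $R^{syn}$ is obtained by gluing two open copies of $\Spf\Prism_R$. The copy $j_-$ is the locus $t\ne0$, and the copy $j_+$ is given by $\varphi\colon\bigoplus_i\Fil^i\Prism_R\to\bigoplus_i I^i$.

\item We have $\Rees(\Prism_{R_0})=A_{\inf}(R_0)[u,t]/(ut-\xi)$ and $I=(d)$. A quasi-syntomic map of quasiregular semiperfectoid rings induces a completely flat map of Rees algebras. Hence a map $R_0\to R$ makes $\Rees(\Prism_R)$ a $(p,ut)$-completely flat $\bZ_p[u,t]$-algebra.

\item The stack $X^{\dR,+}$ is the base change of $X^{\cN}$ along the de Rham map $\bA^1/\bG_m\to\bZ_p^{\cN}$. For a chart it is the Rees stack of $A_{\cris}(R)=\Prism_{R/p}$ with its Hodge filtration, and
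\[
\Rees(A_{\cris}(R))=\Rees(\Prism_R)\hot_{\bZ_p[u]}P_0,\qquad P_0=\bigoplus_{j\ge0}\bZ_p\gamma_j(u).
\]
(For $R_0$ this is the divided power filtration; the general case is its base change.) The element $c=d/p$ is a unit of $A_{\cris}(R)$.
\end{enumerate}

\subsection{Hodge--Tate weights}
We say that an $F$-gauge on $X$ has \emph{weights in $[0,n]$} if its value on every chart $R$ lies in $\cG_n(\Prism_R)$. For perfect complexes, Lemma \ref{lm:weights} and the graded Nakayama lemma show that this is the usual condition on the graded Hodge realization. By (1) and (2),
\begin{equation}\label{eq:Fgauges}
\cD_{qc,[0,n]}(X^{syn})=\lim_R\MF_n(\Prism_R).
\end{equation}

\begin{lm}\label{lm:W}
For $X=\Spf W$ this notion of weights agrees with that of \cite[\S2.6]{TVX}. An object of $\cD_{qc,[0,n]}(W^{syn})$ is perfect (resp.~a vector bundle) if and only if its pullback $\cM$ to $W^{\dR,+}=\bA^1/\bG_m$ is.
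\end{lm}
\begin{proof}
Every chart receives a map from the perfectoid chart $R_k=W\hot R_0$, so it suffices to consider the value $N$ on $R_k$. Write $A_{\inf}=A_{\inf}(R_k)$. By Lemma \ref{lm:weights}, our condition says that $t\colon N^i\to N^{i-1}$ is invertible for $i\le0$ and $u\colon N^i\to N^{i+1}$ is invertible for $i\ge n$. By completeness this can be tested modulo $[p^\flat]$. In \cite{TVX} the same condition is imposed on the pullback to $k^{\cN}$. The map to $W^{\cN}$ from the Rees stack of a prism over $W$ is natural in the prism \cite[Remark 5.5.19]{Bha}. Apply this to
\[
(A_{\inf},\xi)\to(A_{\inf}/[p^\flat],p)\leftarrow(W,p).
\]
The second arrow is faithfully flat, so the two conditions agree.

Give $R_k$ the trivial filtration. The kernel $J$ of the surjection $\Lambda(A_{\inf})\to\Lambda(R_k)$ consists of matrices divisible by $\xi$. Since $\Lambda(A_{\inf})$ contains all matrices divisible by $\xi^n$, we get $J^{n+1}\subset\xi\Lambda(A_{\inf})$. Hence a complete complex over $\Lambda(A_{\inf})$ is perfect (resp.~finite projective) if its base change to $\Lambda(R_k)$ is. The base change of $N$ is $\cM\hot_WR_k$.
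\end{proof}

\section{Construction of the functor $\cD_{qc,[0,n]}(X^{syn})\to\DMF^{(m)}_{[0,n]}(X)$}

\subsection{The rings $A_m$}
For a chart $R$ define a filtered subring $A_m(R)\subset A_{\cris}(R)$ by
\[
\Fil^iA_m(R)=\mathrm{im}(\Fil^i\Prism_R)+p^m\Fil^iA_{\cris}(R).
\]
It is functorial in $R$. To study it, fix a map $R_0\to R$ and consider the graded subrings
\[
P_m=\bZ_p[u]+p^mP_0\quad(m\ge0),\qquad Q_s=\bZ_p[u]+p^{s-1}\bZ_p[u,u^p/p]\quad(s\ge1)
\]
of $\bQ_p[u]$. Put $j_P=p\,l_m$ for $P=P_m$ and $j_P=ps$ for $P=Q_s$. Each such $P$ agrees with $\bZ_p[u]$ in degrees $<j_P$. In degree $j\ge j_P$ it is generated by
\begin{equation}\label{eq:generators}
p^m\gamma_j(u)\quad(P=P_m),\qquad\qquad p^{\,s-1-\lfloor j/p\rfloor}u^j\quad(P=Q_s).
\end{equation}
In particular $u^{j_P}\in pP$.

\begin{lm}\label{lm:rings}
Let $P$ be one of these rings. Then $\Rees(\Prism_R)\hot_{\bZ_p[u]}P$ is the Rees algebra of a $p$-torsion-free filtered ring $\Prism_P$ with $I=(d)$. Its underlying ring is $\Prism_R\hot_{\bZ_p[u]}P$, where $u\mapsto\xi$. The map $\Prism_R\to\Prism_P$ is an isomorphism on $\gr^i$ for $i<j_P$. Finally, $\Prism_{P_m}=A_m(R)$.
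\end{lm}
\begin{proof}
Since $u$ is nilpotent in $P/p$, the completion is $p$-adic, and by \S\ref{ss:charts}(3) the algebra is $p$-completely flat over $P[t]$. So both the algebra and its derived quotient by $t$ are discrete and $p$-torsion-free. The quotient is $\gr\Prism_R\hot_{\bZ_p[u]}P$. It vanishes in negative degrees and agrees with $\gr\Prism_R$ in degrees $<j_P$. Thus the algebra is a Rees algebra, and its underlying ring is obtained by setting $t=1$.

The maps $\Prism_{P_m}\to\Prism_{P_0}=A_{\cris}(R)$ and $\Prism_{Q_s}\to\Prism_{Q_1}$ are isogenies, hence injective. The filtered image of the first is $A_m(R)$, by right exactness of the completed tensor product.

It remains to see that $d=pc$ is a nonzerodivisor. This is clear in $A_{\cris}(R)$. Viewing $d$ as a polynomial in $u$, we have $Q_1=\bZ_p[u,c]/(pc-d)$ and $Q_1/p=(\bF_p[u]/u^p)[c]$. By flatness $c$ is a nonzerodivisor in $\Prism_{Q_1}/p$, hence in $\Prism_{Q_1}$.
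\end{proof}

The lemma shows that the algebras $\Rees(A_m(R))$ are compatible with base change between charts.

\subsection{Level structures}
By flatness, the image of $\Rees(\Prism_R)$ in $\Rees(A_{\cris}(R))/p^m$ is the quotient of $\Rees(\Prism_R)$ by the elements
\[
p^{\max(0,\,m-\ord j!)}u^j,\qquad j\ge0 .
\]
These are the equations of $Z_m$. Thus $Z_0$ is empty, $Z_1$ is given by $p=u^p=0$, and the other $Z_m$ are nilpotent thickenings of $Z_1$. For $m\le p$ the ideal of $Z_m$ is $(p,u^p)^m$. Put
\[
\cG_n^{(m)}(X)=\lim_R\cG_n(A_m(R)).
\]
The category $\cG^{(0)}_n(X)$ is a full subcategory of $\cD_{qc}(X^{\dR,+})$, that of filtered crystals with weights in $[0,n]$. The following form of Milnor patching describes the other levels.

\begin{pr}\label{pr:Milnor}
Base change is a fully faithful functor from $\cG_n^{(m)}(X)$ to the category of objects $\cM\in\cG_n^{(0)}(X)$ with a level $m$ structure. Its essential image contains every such object with $\cM$ cohomologically bounded above.
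\end{pr}
\begin{proof}
We may assume $m\ge1$ and work on a chart. Let $\mathsf A=\Rees(A_{\cris}(R))$, and let $\mathsf C_m\subset \mathsf A/p^m$ be the image of $\Rees(\Prism_R)$. There is an exact sequence
\[
0\to\Rees(A_m(R))\to\mathsf A\oplus\mathsf C_m\to\mathsf A/p^m\to0 .
\]
Consider the category of pairs $(K,L)$ of complete graded complexes over $\mathsf A$ and $\mathsf C_m$, with an isomorphism $K/p^m\simeq L\otimes_{\mathsf C_m}\mathsf A/p^m$. The base change functor to this category has the right adjoint $K\times_{K/p^m}L$. By the exact sequence the unit is an isomorphism. This is full faithfulness.

Let $(K',L')$ be the cone of the counit at a bounded above pair. It is bounded above and is killed by the right adjoint, so $L'\simeq K'[1]$. Suppose $K'\neq 0$, and let $H^s(K')$ be its top cohomology. Then $L'$, and therefore $K'/p^m$, has no cohomology in degrees $\ge s$. This contradicts the derived Nakayama lemma. So every bounded above pair comes from a complex $N$ over $\Rees(A_m(R))$.

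Now let $(K,L)$ be a pair with $K\in\cG_n(A_{\cris}(R))$ bounded above. The map $\mathsf C_m\to\mathsf A/p$ is a surjection onto $\mathsf C_1$ with nilpotent kernel, followed by a faithfully flat map, because $P_0/p$ is free over $\bF_p[u]/u^p$. The same holds modulo $t$, where all the rings are non-negatively graded. By faithful flatness and d\'evissage along the nilpotent kernel, $L$ is bounded above and $L/t$ vanishes in negative degrees. Hence $N$ exists and $N/t$ vanishes in negative degrees. Since $\overline N=\overline K$, Lemma \ref{lm:weights} gives $N\in\cG_n(A_m(R))$.
\end{proof}

\subsection{The divided Frobenius}

\begin{lm}\label{lm:numbers}
We have $n_m\le(p-1)l_m$ and $n_m\to\infty$. If $m\le p-1$, then $l_m=m+1$. Moreover $n_m=(m+1)(p-1)$ for $m\le p-2$, and $n_{p-1}=p(p-1)-1$.
\end{lm}
\begin{proof}
Write $l=l_m$ and use $\ord(ps)!=s+\ord s!$. We have $[pl]\le pl-\ord(pl)!\le pl-m-1$, which gives the first inequality. Minimality of $l$ gives $m+1-l\ge\ord(l-1)!$, which tends to infinity with $m$. The value of $l_m$ for $m\le p-1$ is immediate. Finally,
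\[
[pl]=\min_{s\ge l}\big((p-1)s-\ord s!\big).
\]
Since $\ord s!\le(s-1)/(p-1)$, the terms with $s\ge p$ are at least $p^2-p-1$, with equality at $s=p$. Hence $[pl]=(p-1)l$ for $l<p$, and $[p^2]=p^2-p-1$.
\end{proof}

Let $\phi$ be the endomorphism of $\bQ_p[u]$ with $\phi(u)=d=p-(p-u)^p$. It is compatible with the Frobenius of $\Prism_R$.

\begin{lm}\label{lm:Frobenius}
Let $l=l_m$. Then $Q_l\subset P_m$. In each of the following cases, $\varphi\otimes\phi$ defines a homomorphism $\psi\colon\Prism_P\to\Prism_{P'}$ with $\psi(\Fil^i\Prism_P)\subset d^i\Prism_{P'}$ for $0\le i\le n$:
\begin{enumerate}
\item $P=P_m$, $P'=Q_l$, and $0\le n\le n_m$;
\item $P=Q_s$, $P'=Q_{s+1}$, and $0\le n<(p-1)s$.
\end{enumerate}
\end{lm}
\begin{proof}
Let $j\ge pl$ and $r=\lfloor j/p\rfloor$. The element $p^{l-1-r}u^j$ is $\gamma_j(u)$ times a number of valuation
\[
l-1+\ord r!\ge\ord(pl)!-1\ge m .
\]
Hence $Q_l\subset P_m$.

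We claim that $\phi$ maps each generator \eqref{eq:generators} of $P$ into $d^nP'$. Note that $j\ge j_P\ge n$ and $c\in Q_1$. In the first case,
\[
d^{-n}\phi\big(p^m\gamma_j(u)\big)=\frac{p^{\,m+j-n}}{j!}\,c^{\,j-n}\in p^{\,l-1}Q_1\subset Q_l,
\]
because $m+[pl]-n\ge l-1$. In the second case, with $r=\lfloor j/p\rfloor\ge s$,
\[
d^{-n}\phi\big(p^{\,s-1-r}u^j\big)=p^{\,s-1+j-r-n}\,c^{\,j-n}\in p^{\,s}Q_1\subset Q_{s+1},
\]
because $j-r\ge(p-1)s>n$. This proves the claim, and so $\psi$ is defined.

The ideal $\Fil^i\Prism_P$ is the completed sum of the products of $\Fil^{i-j}\Prism_R$ with the degree $j$ part of $P$. For $j<j_P$ such a product comes from $\Fil^i\Prism_R$, which $\varphi$ maps to $d^i\Prism_R$. For $j\ge j_P$ we use the claim. Since $d^i\Prism_{P'}$ is $p$-complete, the lemma follows.
\end{proof}

By part (1), the crystalline Frobenius makes $A_m(R)$ an $n$-frame for $n\le n_m$. This structure does not depend on the map $R_0\to R$, and $\Prism_R\to A_m(R)$ is a morphism of $n$-frames, natural in $R$.

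\begin{df}\label{df:DMF}
For $0\le n\le n_m$, the category of \emph{Fontaine--Laffaille modules of level $m$} is
\[
\DMF^{(m)}_{[0,n]}(X)=\Eq\big(T,\tau\colon\cG_n^{(m)}(X)\rightrightarrows\cG_0^{(m)}(X)\big)=\lim_R\MF_n(A_m(R)).
\]
The functor $\Phi_m$ is obtained from \eqref{eq:Fgauges} by base change along $\Prism_R\to A_m(R)$.
\end{df}

\subsection{Level zero}

\begin{pr}\label{pr:levelzero}
For $n\le p-1$ we have $\DMF^{(0)}_{[0,n]}(W)=\DMF^{\mathrm{big}}_{[0,n]}(W)$ and $\Phi_0\simeq\Phi_{\Maz}$.
\end{pr}
\begin{proof}
Make $W$ a frame with $\Fil^1=0$, $I=(p)$ and $\varphi=\sigma$. Then $\cG_n(W)=\cD_{qc,[0,n]}(\bA^1/\bG_m)$ and $T\cM=\sigma^*(\cM_{t=p})$. This frame maps to every $A_0(R)$. If the pullback of some $\cM\in\cD_{qc}(\bA^1/\bG_m)$ lies in $\cG_n(A_0(R_k))$, then $\cM\hot_WR_k$ has weights in $[0,n]$, and so does $\cM$. By descent $\cG_n^{(0)}(W)=\cG_n(W)$; this holds for every $n$. The first assertion follows.

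We recall the construction of $\Phi_{\Maz}$ from \cite[\S4]{TVX}. Let $\cB$ be the Rees stack of $(W,p^{[\bullet]})$. By Drinfeld's theorem \cite[Theorem 1]{TVX}, there is a \emph{unique} isomorphism between the composites
\[
\cB\to k^{\cN}\to W^{\cN},\qquad \cB\to\bA^1/\bG_m\to W^{\cN}.
\]
Pullback from $k^{\cN}$ to $\cB$ is fully faithful in weights $[0,p-1]$. So this isomorphism identifies the pullbacks to $k^{\cN}$ of an $F$-gauge and of its de Rham realization. One then inverts $u$.

For a chart put $A=A_{\cris}(R)$, and consider the commutative square of rings with filtrations
\[
\begin{CD}
\Prism_R @>>> A\\
@V{\varphi}VV @VV{\varphi}V\\
(A,p^\bullet) @>>> (A,p^{[\bullet]}).
\end{CD}
\]
The left arrow factors through $\Prism_{R/p}$ with its Nygaard filtration. As $R$ varies, the Rees stacks of the bottom row form flat covers of $k^{\cN}$ and $\cB$, via $\sigma\colon W\to A$. The square therefore descends to an isomorphism between the two composites above, which must be Drinfeld's. Our identification of the functors $T$ for $\Prism_R$ and $A$ comes from the same square: the bottom arrow is an equivalence on $\cG_{p-1}$, and one inverts $u$ over $(A,p^\bullet)$. Hence the two constructions agree.
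\end{proof}

\section{The equivalence $\cD_{qc,[0,n]}(X^{syn})\to\DMF^{(m)}_{[0,n]}(X)$}

We now finish the proof of Theorem \ref{th:all}. Write $l=l_m$ and let $n\le n_m$. In Steps 1 and 2 we assume $n<(p-1)l$. It suffices to show that $\MF_n(\Prism_R)\to\MF_n(A_m(R))$ is an equivalence for each chart, so we may fix a map $R_0\to R$.

\subsection{Step 1: the tower}
By Lemma \ref{lm:Frobenius} we have morphisms of $n$-frames
\[
\Prism_R\to\cdots\to\Prism_{Q_{l+2}}\to\Prism_{Q_{l+1}}\to\Prism_{Q_l}\to A_m(R).
\]
By Lemma \ref{lm:rings}, all of them are isomorphisms on $\gr^i$ for $i<pl$, hence for $i<n$. Apply Lemma \ref{lm:contraction} with the maps $\psi$ of Lemma \ref{lm:Frobenius}. We obtain
\[
\lim_{s\geq l}\MF_n(\Prism_{Q_s})\iso\MF_n(\Prism_{Q_l})\iso\MF_n(A_m(R)).
\]

\subsection{Step 2: the limit}
Fix $r\ge1$. In degrees $\ge p(s+r)$ we have $Q_{s+r}=p^rQ_s$. Hence the transition map factors as
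\[
Q_{s+r}/p^r\to\bZ_p[u]/(p^r,u^{p(s+r)})\to Q_s/p^r,
\]
where the first arrow kills these degrees. Both arrows are maps of $\bZ_p[u]$-algebras, so the towers $\{Q_s/p^r\}_s$ and $\{\bZ_p[u]/(p^r,u^s)\}_s$ are pro-isomorphic. By flat base change, so are $\{\Prism_{Q_s}/p^r\}_s$ and $\{\Prism_R/(p^r,\xi^s)\}_s$. The sequence $(p,\xi)$ is regular in $\Prism_R$ and defines the $(p,I)$-adic topology. Therefore
\[
\cG_0(\Prism_R)=\lim_{r,s}\cD\big(\Prism_R/(p^r,\xi^s)\big)=\lim_{r,s}\cD(\Prism_{Q_s}/p^r)=\lim_s\cG_0(\Prism_{Q_s}).
\]
Lemma \ref{lm:cartesian}, applied to the maps from $\Prism_R$ and from $\Prism_{Q_s}$ to $\Prism_{Q_l}$, gives the same statement for $\cG_n$. Equalizers commute with limits, so $\MF_n(\Prism_R)=\lim_s\MF_n(\Prism_{Q_s})$. Together with Step 1, this shows that $\Phi_m$ is an equivalence.

\subsection{Step 3: the endpoint}
By Lemma \ref{lm:numbers}, the only remaining case is $n=(p-1)l$. As in \cite[Remark 5.21]{TVX}, we use the section $v_1$ of $\cO\{p-1\}/p$ on $\bZ_p^{syn}$. On a chart it is a unit multiple of $u^pt$ \cite[\S6.2]{Bha}. Thus $v_1^l\colon\cO\{-n\}\to\cO/p$ is a morphism in $\cD_{qc,[0,n]}(X^{syn})$. It is non-zero, because $\xi$ is a nonzerodivisor in $\Prism_R/p$.

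The values of $\Phi_m(\cO\{-n\})$ are free and those of $\Phi_m(\cO/p)$ are discrete. So the mapping spaces in the equalizer are discrete, and $\Phi_m(v_1^l)$ is determined by its values on charts. These vanish, since $u^{pl}\in pP_m$. Hence $\Phi_m$ is not faithful. With Proposition \ref{pr:levelzero}, this proves Theorem \ref{th:all}.\qed

\section{Level one and the Sen operator}

From now on $X=\Spf W$. By Theorem \ref{th:all} and Lemma \ref{lm:numbers}, $\Phi_1$ is an equivalence for $n\le 2p-3$ and all $p$. We make its target explicit.

\subsection{Filtered complexes with a Sen operator}
The stack $Z_1$ is the de Rham component of $W^{\cN}_{red}$. Indeed, that component is the classifying stack of a flat group scheme over $(\bA^1/\bG_m)\otimes\bF_p$, and the de Rham map is its canonical cover \cite[\S2.4]{TVX}. The category $\cD_{qc}(Z_1)$ is a full subcategory of the category of graded complexes over $k[t,\Theta]$, where $\deg\Theta=-p$ \cite[\S6.5.3]{Bha}.

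Over $t\neq0$ the group is $\bG_m^\sharp=\ker(F\colon\bW^\times\to\bW^\times)$, where $\bW$ is the Witt scheme. There $\Theta$ is the Sen operator. It is given by the point $1+[\epsilon]\in\bG_m^\sharp(k[\epsilon]/\epsilon^2)$, with the sign for which it acts by $1$ on the Hodge--Tate ideal $\cI$. It identifies $\cD_{qc}(B\bG_{m,k}^\sharp)$ with the category of complexes over $k[\Theta]$ on whose cohomology $\Theta^p-\Theta$ is locally nilpotent \cite[\S3.5]{BL}.

Proposition \ref{pr:Milnor} now gives a fully faithful, colimit-preserving functor $\cG_n^{(1)}(W)\to\sS_n$. Under it, $\tau$ becomes $(\cM,\Theta)\mapsto(M,\Theta)$. In $\sS_n$ we have
\begin{equation}\label{eq:RHom}
\RHom\big((\cM,\Theta),(\cM_1,\Theta)\big)=\mathrm{Fib}\Big(\RHom(F^\bullet,F_1^\bullet)\xrightarrow{[\Theta,\,\cdot\,]}\RHom(F^\bullet,F_1^{\bullet-p})/p\Big).
\end{equation}
For $0\le i\le n$ and $a\in\bF_p$, let $W\langle i,a\rangle$ be the lattice $W\langle i\rangle$ with $\Theta=a$ on $M/p$. Let $\sS_n^{\nil}$ be the subcategory generated by these lattices. Call a lattice \emph{nilpotent} if $\Theta^p-\Theta$ is nilpotent on $M/p$.

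\begin{lm}\label{lm:nil}\leavevmode
\begin{enumerate}
\item An object $Y\in\sS_n$ lies in $\sS_n^{\nil}$ if and only if $\tau Y\in\sS_0^{\nil}$. Every nilpotent lattice lies in $\sS_n^{\nil}$.
\item The image of $\cG_n^{(1)}(W)$ in $\sS_n$ is $\sS_n^{\nil}$.
\item Colimit-preserving functors $\sS_n^{\ind}\to\sS_0$ are equivalent, by restriction, to functors on lattices which take short exact sequences to fibre sequences. The same holds for $\sS_n^{\nil}$ and nilpotent lattices.
\item If $\cM$ is perfect, then $(\cM,\Theta)\in\sS_n^{\ind}$.
\end{enumerate}
\end{lm}
\begin{proof}
(1) One implication is clear. Let $\tau Y\in\sS_0^{\nil}$. Passing to the cone of the coreflection, we may assume $\RHom(W\langle i,a\rangle,Y)=0$ for all $i,a$. The case $i=0$ gives $\tau Y=0$. By \eqref{eq:RHom}, the case $a=0$ says that $\Theta\colon F^i\to F^{i-p}/p$ is an isomorphism for $0\le i\le n$. So $F^i=0$ by induction on $i$. For a nilpotent lattice, triangularize $\Theta$ on $M/p$ and lift the flag to $M$. This exhibits $\tau Y$ as an iterated extension of the $W\langle0,a\rangle$.

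(2) The object $I^a\otimes A_1\langle i\rangle$ maps to $W\langle i,a\rangle$, so the image contains $\sS_n^{\nil}$. By (1) it remains to show that the $I^a\otimes A_1$, $a\in\bZ$, generate $\cG_0^{(1)}(W)$. Let $E$ be right orthogonal to them, and regard $E$ as a complex on $W^{\Prism}$. Then $\RHom(\cI^a,E)=0$ for all $a$, and hence $\RHom(\cI^a,E/(p,\cI))=0$. So each $\Theta-a$ is invertible on the restriction of $E$ to $W^{\Prism}_{red}=B\bG_{m,k}^\sharp$. Their product $\Theta^p-\Theta$ is locally nilpotent. Thus the restriction vanishes, and $E=0$.

(3) Lattices, and nilpotent lattices, are closed under extensions in $\sS_n$. By \eqref{eq:RHom}, $\RHom$ between two of them lies in degrees $0$ and $1$. Let $\mathcal V$ be either exact category. The functor $\cD^b(\mathcal V)\to\sS_n$ is bijective on $\Hom$ and $\Ext^1$ between objects of $\mathcal V$, hence injective on $\Ext^2$. So the higher $\Ext$ groups of $\mathcal V$ vanish too, and the functor is fully faithful. By \eqref{eq:RHom}, the reduction modulo $p$ of a lattice is compact. Hence the subcategory generated by $\mathcal V$ is the $p$-completion of $\mathrm{Ind}(\cD^b(\mathcal V))$. Now use the universal property of the bounded derived category of an exact category \cite[\S7.4]{BCKW}.

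(4) Represent $\cM$ by a bounded complex of finite sums of the $W\langle i\rangle$, $0\le i\le n$, and represent $\Theta$ by a map of complexes.
\end{proof}

\subsection{The twist of a lattice}
Assume from now on that $n\le 2p-3$.

\begin{lm}\label{lm:Tw}
Formulas \eqref{eq:twist} and \eqref{eq:twistSen} define an exact functor $\Tw$ from lattices in $\sS_n$ to nilpotent lattices in $\sS_0$. It does not depend on the lifts $\widetilde\Theta$.
\end{lm}
\begin{proof}
The map $g=1+p^{p-1}\widetilde\Theta$ is an automorphism of $M$, and $M_\Theta=g\widetilde M\supset M$. Under the isomorphism $g\colon\gr(M/p)=\widetilde M/p\to M_\Theta/p$, formula \eqref{eq:twistSen} reads
\[
\Theta'=-\deg+\gr\Theta,
\]
where $\gr\Theta$ has degree $-p$. The two summands commute, and the second has square zero. So $\Theta'$ is well defined and $\Theta'^p-\Theta'$ is nilpotent.

For $i\le n$ and $b\in F^{i-p}$ we have
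\begin{equation}\label{eq:cong}
p^{\,p-i}b\equiv g_{i-p}(b)\pmod{pM}.
\end{equation}
Let $f\colon M_1\to M_2$ be a morphism of lattices, with lifts chosen arbitrarily on both sides. Then $f\widetilde\Theta=\widetilde\Theta f+ph$ with $h(F^i)\subset F^{i-p}$. By \eqref{eq:cong},
\[
f(g_i(e))\equiv g_i(fe)+g_{i-p}(he)\pmod{pM_2}.
\]
So $f$ maps $(M_1)_\Theta$ to $(M_2)_\Theta$, and its reduction is $\gr f+\gr h$. This commutes with $\Theta'$, since a composite of two maps of degree $-p$ is zero. Taking $f=\mathrm{id}$ proves independence of the lift. For exactness, choose a filtered splitting of a short exact sequence and a block triangular lift.
\end{proof}

\subsection{The Sen derivation of $A_{\cris}$}
Put $A_{\inf}=A_{\inf}(R_k)$ and $A=A_{\cris}(R_k)$. Let $s\colon A\to\bW(A/p)$ be the map of $\delta$-rings lifting the projection. The map $\Spec A/p\to\Spec A_{\inf}/(p,d)$ is the pullback of $\Spec k\to B\bG_{m,k}^\sharp$. It is the torsor of isomorphisms between the Cartier--Witt divisors $d$ and $p$, and the universal isomorphism is multiplication by $s(c)$. Hence there is an $A_{\inf}$-linear derivation $\partial$ of $A/p$ such that
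\begin{equation}\label{eq:partial}
\bW(1+\epsilon\partial)\big(s(c)\big)=s(c)(1+[\epsilon])=s(c)+[\epsilon c].
\end{equation}
In particular $\partial c=c$. The section $d=p\otimes c$ of $\cI$ is invariant, so the Sen operator on $A/p$ is $-\partial$.

Let $\eta=\delta(\xi)\in A_{\inf}^\times$ and $y=\xi^p/(p\eta)$. Then $c=\eta(1+y)$, and $\gamma_j(y)$ is a unit multiple of $\gamma_{pj}(\xi)\in\Fil^{pj}A$.

\begin{lm}\label{lm:partial}
We have $\varphi(y)=p^{p-1}(1+pz)$ for an element $z\in A$. In $A/p$,
\[
\partial\gamma_j(y)=(1+y)\gamma_{j-1}(y)\quad(j\ge1),\qquad \partial z=1 .
\]
\end{lm}
\begin{proof}
We have $\varphi(y)=d^p/(p\varphi(\eta))=p^{p-1}(1+y)^p\eta^p/\varphi(\eta)$. Write $\eta^p/\varphi(\eta)=1+pa$ with $a\in A_{\inf}$, and write $(1+y)^p=1+p\ell$ with $\ell=\sum_{j=1}^pp^{-1}(p)_j\gamma_j(y)$. This gives the first formula, with $z\equiv a+\ell\pmod p$.

Let $S$ be the set of $x\in A$ such that $\bW(1+\epsilon\partial)(s(x))=s(x)+[\epsilon\,\partial x]$. The map $b\mapsto[\epsilon b]$ is additive and $s(x)[\epsilon b]=[\epsilon xb]$, so $S$ is a subring. It contains $A_{\inf}$, and it contains $c$ by \eqref{eq:partial}. Hence it contains $y$ and $1+pz$. We have
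\[
\delta\big(s(x)+[\epsilon b]\big)=s(\delta x)+[-\epsilon x^{p-1}b].
\]
Apply $\delta$ to the equation defining $S$ and look at the first Witt coordinate. We find that, for $x\in S$,
\[
\partial(\delta x)=-x^{p-1}\partial x\qquad\text{and}\qquad\delta x\in S .
\]

Suppose that $x=\gamma_{p^r}(y)$ lies in $S$. The element $\varphi(x)/p$ is a $\bZ_p$-multiple of $(1+pz)^{p^r}$, so it lies in $S$ and is killed by $\partial$. Thus $x^p/p=\varphi(x)/p-\delta x$ lies in $S$, and $\partial(x^p/p)=x^{p-1}\partial x$. Now $x^p/p$ is a $\bZ_p^\times$-multiple of $\gamma_{p^{r+1}}(y)$, and $\partial y=1+y$. By induction $\partial$ agrees with $(1+y)\,d/dy$ on all $\gamma_{p^r}(y)$, and hence on all $\gamma_j(y)$. In particular $\partial z=\partial\ell=(1+y)^p=1$.
\end{proof}

\subsection{The Frobenius twist at level one}
For a nilpotent lattice let $\Theta_{ss}$ be the semisimple part of $\Theta$. Put $\Theta^\circ=\Theta$ if $p$ is odd and $\Theta^\circ=\Theta_{ss}$ if $p=2$. In the latter case $n\le1$, so the filtration imposes no condition on the operator.

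\begin{pr}\label{pr:T}
For nilpotent lattices there is a natural isomorphism $T(\cM,\Theta)\simeq\sigma^*\Tw(\cM,\Theta^\circ)$.
\end{pr}
\begin{proof}
Let $N$ be the value of $(\cM,\Theta)$ on $A_1=A_1(R_k)$. By Proposition \ref{pr:Milnor}, $N^i$ consists of the elements of $\Fil^i(M\otimes A)$ whose reduction modulo $p$ descends to $Z_1$. The Rees module of $M\otimes A/p$ has no $t$-torsion, so descent can be tested at $t=1$. Therefore
\begin{equation}\label{eq:N}
N^i=\{x\in\Fil^i(M\otimes A):(\Theta-\partial)x=0\text{ in }M\otimes A/p\}.
\end{equation}
In particular $\Fil^iA_1=\ker(\partial\colon\Fil^iA\to A/p)$. Consider
\[
U=(1+y)^{\widetilde\Theta}=\sum_{j\ge0}\gamma_j(y)\,(\widetilde\Theta)_j .
\]
The series converges $p$-adically, since $(\Theta)_p=\Theta^p-\Theta$ is nilpotent. It is a filtered automorphism of $M\otimes A$ with inverse $(1+y)^{-\widetilde\Theta}$. By Lemma \ref{lm:partial}, $\partial U=\Theta U$, so that $(\Theta-\partial)\circ U=-U\circ\partial$. Hence $N^i=U\,\Fil^i(M\otimes A_1)$. Choose a basis of $M$ adapted to the filtration. Then $N$ is free on the elements $Ue$, where $Ue$ has degree $i$ if the basis vector $e$ has weight $i$.

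It follows that $TN$ is free, so $T(\cM,\Theta)$ is a lattice $(M',\Theta_{M'})$. Applying $T$ to the counit $\tau\to\mathrm{id}$ gives a natural map $\sigma^*M\to M'$. It is an isogeny, because $d=pc$ with $c\in A^\times$. So $M'$ is naturally a lattice in $\sigma^*M[1/p]$. We drop $\sigma^*$ from the notation. The elements $d^{-i}\varphi(U)e$ form a basis of $M'\otimes A$. By \eqref{eq:N} for $M'$, their reductions are killed by $\Theta_{M'}-\partial$. These two properties determine $M'$ and $\Theta_{M'}$.

By Lemma \ref{lm:partial},
\[
\varphi(U)=\sum_{j\ge0}\frac{p^{(p-1)j}}{j!}(1+pz)^j(\widetilde\Theta)_j .
\]
Let $p$ be odd. The terms with $j\ge2$ are divisible by $p^{2p-2}$. Since $i\le2p-3$, we get from \eqref{eq:cong}
\begin{equation}\label{eq:basis}
d^{-i}\varphi(U)e\equiv c^{-i}\big(g_i(e)+z\,g_{i-p}(\widetilde\Theta e)\big)\pmod{pM\otimes A}.
\end{equation}
Let $p=2$. For $j\geq 1$, the number $2^j/j!$ is divisible by $4$ unless $j$ is a power of $2$, in which case it has valuation $1$. Modulo $2$ we have $(\Theta)_{2^r}=\Theta^{2^r}-\Theta^{2^{r-1}}$ for $r\ge1$. Thus
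\[
\varphi(U)\equiv1+2\lim_r\Theta^{2^r}=1+2\Theta_{ss}\pmod 4 .
\]
Since $i\le1$, the congruence \eqref{eq:basis} holds with $\Theta$ replaced by $\Theta^\circ$; its second term is then zero modulo $2M\otimes A$.

In both cases the elements \eqref{eq:basis} lie in $M_{\Theta^\circ}\otimes A$. Their reductions are
\[
x=c^{-i}(1+z\gr\Theta^\circ)v,
\]
where $v\in\gr^i(M/p)$ runs through a homogeneous basis. These form a basis, as $(\gr\Theta^\circ)^2=0$. Hence $M'=M_{\Theta^\circ}$. Finally, $\partial c=c$ and $\partial z=1$ give
\[
\partial x=-ix+c^{-i}(\gr\Theta^\circ)v=(-\deg+\gr\Theta^\circ)x .
\]
So $\Theta_{M'}=-\deg+\gr\Theta^\circ$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Sen}]
By Theorem \ref{th:all} and Lemma \ref{lm:nil}(2), $\cD_{qc,[0,n]}(W^{syn})$ is the equalizer of $T$ and $\tau$ on $\sS_n^{\nil}$. By Lemmas \ref{lm:Tw} and \ref{lm:nil}(3), $\sigma^*\Tw$ extends to a functor $\sS_n^{\ind}\to\sS_0^{\nil}$. By Proposition \ref{pr:T} and Lemma \ref{lm:nil}(3), its restriction to $\sS_n^{\nil}$ is $T$. If $Y\in\sS_n^{\ind}$ and $\sigma^*\Tw Y\simeq\tau Y$, then $Y\in\sS_n^{\nil}$ by Lemma \ref{lm:nil}(1). So the equalizers on $\sS_n^{\nil}$ and on $\sS_n^{\ind}$ agree. The last assertion is Lemma \ref{lm:W}.
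\end{proof}

\subsection{Weights $[0,p-1]$}

\begin{proof}[Proof of Theorem \ref{th:AS}]
In weights $[0,p-1]$, a map $F^\bullet/p\to F^{\bullet-p}/p$ is the same as an endomorphism $\Theta$ of $M/p$. Indeed, $\RHom(F^\bullet,F_1^{\bullet-p})=\RHom(M,M_1)$, as one checks on the generators $W\langle i\rangle$.

Let $\sS'\subset\sS_{p-1}$ consist of the objects for which $\Theta^p-\Theta$ is locally nilpotent on $H^*(M/p)$. It contains $\sS_{p-1}^{\nil}$. For such an object $M/p$ is functorially the sum of the generalized eigenspaces of $\Theta$, so $\Theta_{ss}$ and $\Theta^\circ$ are defined. For $\theta\colon G^{p-1}\to G^0$ put
\[
\kappa(\Theta)=\pi\Theta^\circ\iota,\qquad \lambda(\theta)=\theta-\deg=(1+\theta)(-\deg)(1+\theta)^{-1}.
\]
Here $\lambda(\theta)$ acts on $\bigoplus_iG^i=\cM_{t=p}/p$. The last expression gives a natural identification $\lambda(\theta)^\circ\simeq\lambda(\theta)$. Define a colimit-preserving functor
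\[
T'\colon\sS'\to\sS_0,\qquad T'(\cM,\Theta)=\sigma^*\big(\cM_{t=p},\lambda\kappa(\Theta)\big).
\]

For a nilpotent lattice, $g=1+p^{p-1}\widetilde\Theta^\circ$ preserves $\widetilde M$ and acts on $\widetilde M/p$ as $1+\kappa(\Theta)$. Also $\gr\Theta^\circ=0$. Hence $\sigma^*\Tw(\cM,\Theta^\circ)=T'(\cM,\Theta)$. By Proposition \ref{pr:T} and Lemma \ref{lm:nil}(3), $T\simeq T'$ on $\sS_{p-1}^{\nil}$. On underlying complexes this is the level zero identification $T\cM\simeq\sigma^*(\cM_{t=p})$, because for lattices both induce the identity of $\sigma^*M[1/p]$.

We claim that $T'$ takes all of $\sS'$ to $\sS_0^{\nil}$. Any $Y\in\sS'$ sits in a fibre sequence $\tau Y\to Y\to Y_1$. We have $G^{p-1}=0$ for $\tau Y$, and $M=0$ for $Y_1$. So $\kappa\simeq0$ for both. But $\sigma^*(\cM_{t=p},-\deg)$ lies in $\sS_0^{\nil}$ for every $\cM$, since it preserves colimits in $\cM$ and sends $W\langle i\rangle$ to $W\langle0,-i\rangle$. This proves the claim.

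By the claim and Lemma \ref{lm:nil}(1), the equalizer of $T'$ and $\tau$ on $\sS'$ is $\DMF^{(1)}_{[0,p-1]}(W)$. By Theorem \ref{th:all}, an $F$-gauge is therefore an object $(\cM,\varphi)\in\DMF^{\mathrm{big}}_{[0,p-1]}(W)$ with an operator $\Theta$ as above and a homotopy
\[
\Theta\simeq\lambda_\varphi\kappa(\Theta),\qquad\text{where }\lambda_\varphi(\theta)=\bar\varphi\circ\sigma^*\lambda(\theta)\circ\bar\varphi^{-1}.
\]
Here $(\cM,\varphi)$ is the image of the $F$-gauge under $\Phi_0=\Phi_{\Maz}$.

Consider the category of tuples $(\cM,\varphi,\Theta,\theta)$ with homotopies $\theta\simeq\kappa(\Theta)$ and $\Theta\simeq\lambda_\varphi(\theta)$. Eliminating $\theta$ gives the category just described. Eliminating $\Theta$ gives the category of $(\cM,\varphi,\theta)$ with a homotopy $\theta\simeq\kappa\lambda_\varphi(\theta)=\pi\lambda_\varphi(\theta)\iota$. This is \eqref{eq:AS}.
\end{proof}

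\begin{rem}[The fibres of $\Phi_{\Maz}$]\label{rem:AS}
Let $\alpha\colon\sigma^*G^0\to G^0$ and $\beta\colon G^{p-1}\to\sigma^*G^{p-1}$ be the components of $\pi\bar\varphi$ and $\bar\varphi^{-1}\iota$. Then \eqref{eq:AS} has the form
\[
\theta-\alpha\,\sigma^*(\theta)\,\beta\simeq\theta_0,
\]
where $\theta_0$ depends only on $(\cM,\varphi)$. If some iterate of $\alpha$ or of $\beta$ is zero, the space of solutions is contractible. If $k$ is algebraically closed and $\cM$ is perfect, a solution exists, since $1-\psi$ is surjective for every $\sigma$-linear endomorphism $\psi$ of a finite-dimensional vector space. Over $\bF_p$ there may be no solution, as the next remark shows.
\end{rem}

\begin{rem}[Extensions of Tate twists]
Let $0<i\le2p-3$, $M=We_0\oplus We_1$, $F^1=\dots=F^i=We_1$ and $F^{i+1}=0$. For $s\in W[1/p]$ and $\theta\in k$ put
\[
\varphi e_0=e_0,\quad\varphi e_1=p^i(e_1+se_0),\qquad\Theta e_0=0,\quad\Theta e_1=-ie_1+\theta e_0 .
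\]
Substituting in \eqref{eq:twist} and \eqref{eq:twistSen}, or in \eqref{eq:AS}, one finds that these data define an $F$-gauge exactly under the following conditions:
\[
\begin{array}{ll}
i<p-1:& s\in W\text{ and }\theta=-i\bar s;\\
i=p-1:& s\in W\text{ and }\theta-\theta^p=\bar s;\\
i=p:& ps\in W\text{ and }\theta=-\overline{ps}\in\bF_p;\\
i>p:& s\in pW\text{ and }\theta=0.
\end{array}
\]
\end{rem}

\subsection{Lattices in crystalline representations}
We normalize Hodge--Tate weights to be the jumps of the Hodge filtration. In the range $[0,p-2]$, the next statement reduces to the classification of Fontaine--Laffaille and Breuil; see \cite[\S1.3]{TVX}.

\begin{cor}\label{cor:lattices}
Let $p$ be odd and $n\le2p-3$. The category of Galois-stable $\bZ_p$-lattices in crystalline representations of the absolute Galois group of $W[1/p]$, with weights in $[0,n]$, is equivalent to the category of the following data:
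\begin{enumerate}
\item a finite free $W$-module $M$ with submodules $M=F^0\supset F^1\supset\dots\supset F^{n+1}=0$, not necessarily direct summands, where $F^i=M$ for $i<0$;
\item $k$-linear maps $\Theta\colon F^i/pF^i\to F^{i-p}/pF^{i-p}$ compatible with the inclusions;
\item an injective $\sigma$-linear map $\varphi\colon M\to M$ whose cokernel has length $\sum_{i\ge1}\rk F^i$.
\end{enumerate}
They are subject to one requirement. For $0\le i\le n$, $a\in F^i$, and $b\in F^{i-p}$ lifting $\Theta a$, the elements
\[
\varphi_i(a,b)=p^{-i}\varphi(a+p^{p-1}b)
\]
lie in $M$, generate $M$, and satisfy $\Theta\varphi_i(a,b)=-i\varphi_i(a,b)+\varphi_i(0,pb)$ in $M/p$.
\end{cor}
\begin{proof}
Let $C$ be the completed algebraic closure of $W[1/p]$, and let $N$ be the value of an $F$-gauge $\cF$ on the chart $\cO_C$. By \cite[Proposition 6.6.3, Theorem 6.6.13]{Bha}, crystalline lattices are equivalent to \emph{reflexive} $F$-gauges. These are the perfect $\cF$ such that $N^i=L\cap\xi^iL'$ for finite free $A_{\inf}(\cO_C)$-modules $L,L'$ with $L[1/\xi]=L'[1/\xi]$. The weights of the representation lie in $[0,n]$ if and only if $\xi^nL'\subset L\subset L'$, that is, if and only if $\cF$ has weights in $[0,n]$.

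We first show that $\cF\in\cD_{qc,[0,n]}(W^{syn})$ is reflexive if and only if $\cM$ is as in (1). Recall that $N/u=\cM\hot_W\cO_C$. If $\cF$ is reflexive, then
\[
F^i\hot\cO_C=(L\cap\xi^iL')/(\xi L\cap\xi^iL')
\]
is a submodule of the free module $L/\xi$, which gives (1). Conversely, assume (1). Then $\cF$ is perfect by Lemma \ref{lm:W}. The module $L=N^0$ is finite free, since $L/\xi$ is. The colimit $L'$ of $N$ along $u$ is finite free, since $\varphi^*L'\simeq TN\simeq L$. Both $N/u$ and $N/(u,t)$ are discrete. By induction on the degree, $N$ and $N/t$ are discrete, and $u$ is injective on both. So $N^i\subset\xi^iL'$ and $N^{i+1}=N^i\cap\xi^{i+1}L'$. Hence $N^i=L\cap\xi^iL'$.

Now let $(\cM,\Theta)$ be as in (1) and (2). We compute its twist. The graded $W[t]$-module $\cM$ is torsion-free, so it has a resolution $0\to\cM_1\to\cM_0\to\cM\to0$ by vector bundles of weights in $[0,n]$. The resolution stays exact modulo $p$. Lift $\Theta$ to $\cM_0/p$ and restrict it to $\cM_1/p$. Then the underlying complex of $\Tw(\cM,\Theta)$ is the finitely generated module
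\[
M'=(M_0)_\Theta/(M_1)_\Theta .
\]

Put $g_i(a,b)=p^{-i}(a+p^{p-1}b)$. For a lattice write $b=\widetilde\Theta a+pb'$. By \eqref{eq:cong}, $g_i(a,b)\equiv g_i(a)+g_{i-p}(b')$ modulo $pM$. So the $g_i(a,b)$ with $0\le i\le n$ generate $M_\Theta$, and \eqref{eq:twistSen} becomes
\begin{equation}\label{eq:last}
\Theta'g_i(a,b)=-i\,g_i(a,b)+g_i(0,pb).
\end{equation}
Every pair $(a,b)$ for $\cM$ lifts to a pair for $\cM_0$. Hence the torsion-free quotient of $M'$ is the submodule $M_\Theta\subset M[1/p]$ generated by the $g_i(a,b)$.

For a lattice, $M_\Theta/M\simeq\widetilde M/M$ has length $\sum_{i\geq1}\rk F^i$. By additivity the same formula gives the length of $M'/M$. So $M'$ is torsion-free if and only if $M_\Theta/M$ has this length. In that case $M'=M_\Theta$, and its operator is given by \eqref{eq:last}. Thus an isomorphism $\sigma^*\Tw(\cM,\Theta)\simeq(M,\Theta)$ is the same as a map $\varphi$ satisfying (3) and the stated requirement. All the complexes involved are modules, so the mapping spaces are the sets of maps respecting the data. The corollary now follows from Theorem \ref{th:Sen}.
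\end{proof}

\end{document}
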